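\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Instance-Optimal Tests of the Solvability of Linear Inequalities in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a test of whether a system of linear inequalities with estimated coefficients has a solution. The test runs in polynomial time and controls size in finite samples, in every dimension, with no condition on the rank, conditioning or solutions of the system. Our main result is that it is instance-optimal when the errors are Gaussian with a covariance comparable to a Kronecker product. At every unsolvable system, it needs at most a polylogarithmic multiple of the sample size of any \emph{stable} test, meaning one that keeps its level when the inequalities and the standard errors are slightly off. The competitor may be designed for that system and may use unlimited computation. Exhaustive search over the nuisance parameter is an example. An explicit condition number gives the required sample size. Under the planted clique conjecture, every polynomial-time stable test, including every tractable relaxation of the exhaustive search, loses a polynomial factor.
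\end{abstract}

\section{Introduction}

Inference in partially identified models often reduces to testing
\begin{equation}\label{H0}
H_0:\quad A(Q)\eta\ge b(Q)\ \text{ for some }\eta,
\end{equation}
where both $A$ and $b$ depend on the unknown distribution $Q$ of the data. One can test the inequalities at every $\eta$ and reject if all values are rejected. This exhaustive search is valid under weak conditions, but it is a nonconvex problem and is impractical when $\eta$ has many components.

\citet{GM} (GM) propose a tractable bootstrap alternative. Its uniform validity requires bounds on a condition number of $A$, on the norm of a solution, and on the number of estimated coefficients. They ask for tractable procedures that are valid under weaker conditions. \citet{CSS} and \citet{BPSSTT} give other tractable tests, under rank conditions. \citet{BM} avoid such conditions when $\eta$ has known bounds, but must then solve nonconvex programs. These papers leave a basic question open. \emph{How many observations are needed to refute a given system, and does a tractable test need more than the exhaustive search?}

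This paper answers the question system by system, up to logarithmic factors, for Gaussian errors whose covariance is comparable to a Kronecker product. That class contains every covariance with a bounded eigenvalue ratio. Let $p$ and $d$ be the numbers of rows and columns that contain estimated coefficients. The numbers of known rows and columns are unrestricted. We attach to each system a number $\nu$, built from the radius and the Gaussian width of its sets of approximate solutions, and show the following.
\begin{enumerate}[i)]
\item One test, which solves $O(d^2\log 2d)$ convex quadratic programs, controls size in finite samples for every system and every covariance structure (Theorem \ref{thmV}). With sub-Gaussian errors, it has high power once $N\gtrsim(1+\nu^2)(\log d)^{1+o(1)}$ (Theorem \ref{thmP}).
\item At \emph{every} system, a stable test needs $N\gtrsim\nu^2/\log (2p)$ to have nontrivial power. Our test therefore matches all stable tests at all systems simultaneously (Theorem \ref{thmO}, the main result).
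\item Under the planted clique conjecture, no polynomial-time stable test has power whenever $N\ge d^{a}(1+\nu^2)$, for any $a<1/4$ (Theorem \ref{thmH}).
\end{enumerate}
The power of the exhaustive search is thus available in polynomial time, although it cannot be obtained by relaxing the search. No test has the property in (ii) if the competitors are unrestricted, and the factor $\log p$ cannot be removed (Proposition \ref{propL}).

The test splits the sample between choosing Farkas multipliers and evaluating them, as in \citet{BPSSTT}. On new data the multipliers do not eliminate $\eta$ exactly, and an unbounded $\eta$ can exploit the residual. We eliminate the residual with further multipliers and repeat. This is an adaptation of the golfing scheme that \citet{Gross} introduced for matrix completion. Each round uses several batches, so that some batch errs in the safe direction, as in the HulC method of \citet{KBW}.

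The lower bound rests on a converse. When $\nu$ is large, a small part of the sampling noise already makes the system nearly solvable. We prove this with the comparison theorem of \citet{Gordon}, which \citet{AL} applied to the condition numbers of random conic programs.

Section \ref{secEx} gives examples and a homogeneous form of \eqref{H0}. Section \ref{secTest} describes the test, and Section \ref{secMain} states its properties. Section \ref{secApp} derives rates in high dimensions. The appendix contains the proofs.

\subsection{Notation}
We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, $(v)_-$ for the negative part of $v$, $\one$ for a vector of ones, and $[k]=\{1,\dots,k\}$. For a matrix $E$, $\|E\|_\infty$ is the largest $\ell_1$ norm of a row. Given a $p\times p$ correlation matrix $\Omega$, possibly singular, we set $\|y\|_\Omega=(y^\top\Omega y)^{1/2}$. Throughout, $\alpha,\beta\in(0,1/2)$ and
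\[
m=\sqrt{2\log(2p)},\qquad L_d=\log(8d)\,(\log\log(8d))^4 .
\]
The letters $c$ and $C$ denote positive constants that depend at most on $\alpha$ and $\beta$.

\section{Motivating examples}\label{secEx}

\begin{example}[Interval outcomes and instruments]
Suppose that $Y^L\le Y\le Y^U$ and $\E[Z(Y-D\theta-W^\top\eta)]=0$, where $Z\ge0$. A value $\theta$ is compatible with the model only if some $\eta$ satisfies
\[
\E[Z(Y^L-D\theta)]\le \E[ZW^\top]\eta\le \E[Z(Y^U-D\theta)].
\]
Here $\eta$ has no natural bound, and weak instruments make $\E[ZW^\top]$ nearly rank deficient.
\end{example}

\begin{example}[Shape restrictions]
In a discrete nonparametric instrumental variables model, the structural function solves linear equations whose coefficients are cell probabilities. Shape restrictions and a hypothesized value of a linear functional add known rows. Both $p$ and $d$ grow with the supports. \citet{CSS} discuss both examples.
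\end{example}

We work with a homogeneous form of \eqref{H0}. Let $A^k\eta\ge b^k$ be the known rows, and set
\[
X=\{z=(z_1,\eta): z_1\ge0,\ A^k\eta\ge z_1b^k\}\subseteq\R^q .
\]
Let $M\in\R^{p\times q}$ consist of the remaining rows of $[-b\ \ A]$. Order the components of $\eta$ so that all columns of $M$ after the first $d\ge1$ are known, and let $\Pi\in\R^{d\times q}$ select the first $d$ coordinates. Then \eqref{H0} implies that $M$ belongs to
\begin{equation}\label{M0}
\mathcal M_0=\{M:\ Mz\ge0\text{ for some }z\in X\text{ with }\Pi z\ne0\}.
\end{equation}

Passing to $\mathcal M_0$ adds only limits of solvable systems, provided the known rows have a solution $\eta^0$. To see this, take $z$ as in \eqref{M0}, and let $z^0=(1,\eta^0)$ and $z_\delta=z+\delta z^0$. The matrix
\[
M_\delta=M-\delta Mz^0(\Pi z_\delta)^\top\Pi/\|\Pi z_\delta\|^2
\]
satisfies $M_\delta z_\delta\ge0$ and tends to $M$ as $\delta\downarrow0$. Such limits are the subject of the impossibility results of GM and \citet{BPSSTT}. From now on, $X=\{z:Fz\ge0\}$ is any known polyhedral cone with $\Pi X\neq\{0\}$.

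\section{Testing Procedure}\label{secTest}

We observe i.i.d.\ matrices $M_1,\dots,M_N$ with mean $M$, whose last $q-d$ columns are nonrandom. Fix a working correlation matrix $\Omega$ for the rows, for instance $I_p$. Its choice affects only power. Set
\[
J=\lceil\log_2(2d)\rceil,\qquad B=\lceil3\log(J^2/\alpha)\rceil,\qquad T=\lceil\log(2d)/\log B\rceil .
\]
Form $BT+1$ disjoint batches of size $n=\lfloor N/(BT+1)\rfloor\ge1$. Denote their averages by $\hat M_0$ and by $\hat M_{t,k}$, for $t\in[T]$ and $k\in[B]$.

For $s\in(0,1]$ and $u\in\R^d$, let $y_s(u)$ be the $y$-component of a solution, selected measurably, of the convex quadratic program
\begin{equation}\label{QP}
\min_{y\ge0,\ \lambda\ge0}\ (\one^\top y)^2+s^{-2}\,y^\top\Omega y
\quad\text{subject to}\quad \Pi^\top u+\hat M_0^\top y+F^\top\lambda=0 .
\end{equation}
By Farkas' lemma, $y\ge0$ is feasible for some $\lambda$ if and only if
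\begin{equation}\label{feas}
u^\top\Pi z+y^\top\hat M_0z\le0\qquad\text{for all }z\in X .
\end{equation}

For each $s\in\{1,1/2,\dots,2^{1-J}\}$, we grow $2d$ trees of depth $T$. Their roots are the signed coordinate vectors $\pm e_1,\dots,\pm e_d$. A node $u$ at depth $t-1$ has the $B$ children
\begin{equation}\label{child}
\Pi(\hat M_{t,k}-\hat M_0)^\top y_s(u),\qquad k\in[B].
\end{equation}
We say that $s$ \emph{succeeds} if all the programs encountered are feasible and every leaf $u$ has $\|u\|_1<1$. \textbf{The test rejects if some $s$ succeeds.}

Since $B^{T-1}<2d$, the test solves fewer than $8Jd^2$ programs.\footnote{For rational data, convex quadratic programs are solvable exactly in polynomial time \citep{KTK}. The vector $u$ enters the optimality conditions of \eqref{QP} only on the right-hand side. With basic solutions, the bit length of the nodes therefore grows additively with the depth.} It is invariant to a common rescaling of the data and uses no variance estimate or critical value.

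\section{Uniform validity and optimality}\label{secMain}

\subsection{Validity}

\begin{assumption}\label{assS}
For all $y\ge0$ and $z\in X$, we have $Q\{y^\top(\hat M_0-M)z\ge0\}\ge1/3$.
\end{assumption}

\begin{remark}
Assumption \ref{assS} holds for every $n$ if $M_1-M$ is symmetrically distributed. By the Berry--Esseen theorem, it also holds for $n\ge9\varrho^2$ if each $\xi=y^\top(M_1-M)z$ satisfies $\E|\xi|^3\le\varrho(\E\xi^2)^{3/2}$. Neither condition restricts the dimensions or the covariance, which may be unknown and singular.
\end{remark}

\begin{theorem}\label{thmV}
If Assumption \ref{assS} holds and $M\in\mathcal M_0$, then the test rejects with probability at most $\alpha$.
\end{theorem}

\subsection{Power}

For $s\in(0,1]$ and $v\in\R^p$, let
\[
Y_s=\{y\ge0:\ \|y\|_1\le1,\ \|y\|_\Omega\le s\},\qquad \psi_s(v)=\max_{y\in Y_s}(-y^\top v).
\]
Since $\|y\|_\Omega\le\|y\|_1$, the quantity $\psi_1(v)=\|(v)_-\|_\infty$ is the largest violation of $v\ge0$. For smaller $s$, only weighted averages of the inequalities that have small variance are counted.

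\begin{definition}\label{defnu}
Let $Z_s=\{z\in X:\psi_s(Mz)\le1\}$ and $K_s=\Pi Z_s$. With $g\sim\mathcal N(0,I_d)$, let
\[
r_s=\sup_{x\in K_s}\|x\|,\qquad w_s=\E\sup_{x\in K_s}g^\top x,\qquad \nu_s=s\,w_s+m\,r_s .
\]
The \emph{statistical condition number} of the system is $\nu(M)=\inf_{0<s\le1}\nu_s$.
\end{definition}

The radius $r_s$ is large when one approximate solution has violations that noise can hide. The width $w_s$ is large when there are so many approximate solutions that one of them can be fitted to the noise. Lemma \ref{lemK} shows that $\nu(M)<\infty$ if and only if $M\notin\mathcal M_0$.

Let $\Sigma_0$ be the covariance of a $p\times d$ matrix with independent $\mathcal N(0,\Omega)$ columns. The next assumption says that the errors are sub-Gaussian relative to $\Sigma_0$. The identity covariance across columns is a normalization. Any known nonsingular one can be absorbed into $X$ by a change of variables.

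\begin{assumption}\label{assG}
Write $M_1=M+E\Pi$. For all $U\in\R^{p\times d}$,
\[
\E\exp\{\operatorname{tr}(U^\top E)\}\le\exp\{\operatorname{tr}(U^\top\Omega U)/2\}.
\]
\end{assumption}

\begin{theorem}\label{thmP}
If Assumption \ref{assG} holds and $N\ge CL_d(1+\nu(M)^2)$, then the test rejects with probability at least $1-\beta$.
\end{theorem}

\subsection{Instance optimality}

\begin{assumption}\label{assN}
The error $E$ is Gaussian with mean zero and covariance $\Sigma$, where $\kappa^{-1}\Sigma_0\preceq\Sigma\preceq\Sigma_0$.
\end{assumption}

The competing tests are told $\Sigma$, so the sample mean $\bar M$ is sufficient. They are arbitrary, possibly randomized, functions of $\bar M$. They may be chosen with knowledge of the true alternative $M$. We ask only that they be insensitive to small inaccuracies.

\begin{definition}\label{defS}
Let $\eps\in(0,1)$. A matrix $M'$ with the same known columns as $M$ is \emph{nearly solvable} if
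\[
M'z\ge-\eps N^{-1/2}\|\Pi z\|\one\qquad\text{for some }z\in X\text{ with }\Pi z\ne0 .
\]
A test is \emph{$\eps$-stable} if it rejects with probability at most $\alpha$ whenever $\bar M$ is Gaussian with a nearly solvable mean and covariance $\Sigma'/N$, where $(1-\eps)\Sigma\preceq\Sigma'\preceq\Sigma$.
\end{definition}

When $\kappa=1$, a stable test keeps its level if each inequality fails by at most $\eps$ standard errors and the covariance is slightly overstated.

\begin{remark}\label{remS}
The \emph{exhaustive search} rejects if
\begin{equation}\label{grid}
\sqrt N\,\psi_1(\bar Mz)>\bigl(\sqrt{2\log(p/\alpha)}+\eps\bigr)\|\Pi z\|\qquad\text{for all }z\in X\text{ with }\Pi z\neq0 .
\end{equation}
It is $\eps$-stable by a union bound over the rows. So is any test that rejects only if every $z$ is rejected, provided the test at each $z$ has the same two tolerances. Any test that rejects only when a stable test does is also stable, and this covers every relaxation of \eqref{grid}. Finally, if the dimensions and a nonsingular $\Sigma$ are fixed, continuity in total variation shows that every test of level $\alpha$ on $\mathcal M_0$ is $\eps$-stable at level $\alpha+o(1)$ as $\eps\to0$.
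\end{remark}

We now state the main result.

\begin{theorem}\label{thmO}
Suppose that Assumption \ref{assN} holds. Let the dimensions, the cone $X$ and the matrix $M$ be arbitrary, and set $H=\eps^{-2}\log(2p)+\eps^{-1}\kappa$.
\begin{enumerate}[i)]
\item If some $\eps$-stable test based on $N_0$ observations has power at least $\alpha+\beta$ at $M$, then $N_0\ge c\,\nu(M)^2/H$.
\item In that case, the test of Section \ref{secTest} has power at least $1-\beta$ at $M$ for all $N\ge CL_dHN_0$.
\item The $\eps$-stable test \eqref{grid} has power at least $1-\beta$ at $M$ if $N\ge C\nu(M)^2$.
\end{enumerate}
\end{theorem}

For fixed $\eps$ and $\kappa$, parts (i) and (iii) identify $\nu(M)^2$ as the sample size needed to refute $M$ by a stable test, up to a factor $\log p$. Part (ii) says that our test, which knows none of $M$, $\eps$ and $\kappa$, attains this sample size up to logarithms.

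The next proposition applies to all tests of level $\alpha$ on $\mathcal M_0$, stable or not. Its first two parts show that the form of Theorem \ref{thmO} is necessary.

\begin{proposition}\label{propL}
Let $\Sigma=\Sigma_0=I$, and consider any test of level $\alpha$ on $\mathcal M_0$ based on $N$ observations. In (i) and (ii), let $q=d=1$, $X=\R_+$ and $a>0$, and let $p$ be a large perfect square.
\begin{enumerate}[i)]
\item If $Na^2\le\frac12\log p$, its power is below $\alpha+\beta$ at some $M$ where an $\eps$-stable test has power $1-\beta$ with $\lceil C/a^2\rceil$ observations.
\item If $Na^2\le c$, its power is below $\alpha+\beta$ at some $M$ where a level-$\alpha$ test has power $1-\beta$ with $\lceil C/(a^2\sqrt p)\rceil$ observations.
\item Let $q=d$, $p=2d$, $X=\{z:z_1\ge0\}$ and $M=\rho\,[I_d\ \ {-I_d}]^\top$. If $N\rho^2\le cd$, its power at $M$ is below $\alpha+\beta$.
\end{enumerate}
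\end{proposition}

\subsection{Comparison to relaxations of the exhaustive search}

The planted clique conjecture concerns the random graph $G(d,1/2)$ and the same graph with a clique planted on $\lfloor d^\gamma\rfloor$ random vertices. It states that, for fixed $\gamma\in(0,1/2)$, every randomized polynomial-time algorithm accepts the two with probabilities that differ by $o(1)$. Its use for lower bounds on tests follows \citet{BR}.

\begin{theorem}\label{thmH}
Assume the planted clique conjecture, and fix $\eps\in(0,1)$ and $a\in(0,1/4)$. Let $q=d=N$, $p=d(d+1)$, $X=\R^d_+$ and $\Sigma=\Sigma_0=I$. No polynomial-time sequence of $\eps$-stable tests has power at least $\alpha+\beta$ at all $M$ with $N\ge d^a(1+\nu(M)^2)$.
\end{theorem}

A stable test must accept nearly solvable systems. To be powerful, it must therefore approximate the radius of a polytope. Our test has to accept only solvable systems, and it never computes $r_s$ or $\nu$. The theorem implies that, under the conjecture, our test is not itself stable: it rejects some systems that are unsolvable but nearly solvable.

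\section{Applications}\label{secApp}

\paragraph{Exponentially many estimated rows and columns.} Let $\rho_1$ be the infimum of $\psi_1(Mz)$ over $z\in X$ with $\|\Pi z\|_1=1$. Then $K_1$ lies in the $\ell_1$ ball of radius $1/\rho_1$, so
\[
\nu(M)\le\bigl(\sqrt{2\log(2d)}+m\bigr)/\rho_1 .
\]
If $\rho_1$ is bounded away from zero, a sample of size polylogarithmic in $p$ and $d$ suffices.

\paragraph{Distance to solvability.} Let $\rho_2$ be the infimum of $\|(Mz)_-\|$ over $z\in X$ with $\|\Pi z\|=1$. This is the Frobenius distance from $M$ to $\mathcal M_0$ with the known columns held fixed, a distance to ill-posedness in the sense of \citet{Ren}. For $\Omega=I_p$ and $s=p^{-1/2}$, we have $r_s=\sqrt p/\rho_2$. Hence
\[
\nu(M)\le(\sqrt d+m\sqrt p)/\rho_2 .
\]
By Proposition \ref{propL}(iii), when $p=2d$ the resulting sample size is minimax optimal among \emph{all} valid tests, up to logarithms.

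\paragraph{Confidence sets.} If $M$ or $X$ depends on a parameter $\theta$, inverting the test gives a confidence set with finite-sample coverage. Under the conditions of Theorem \ref{thmO}, consider any value of $\theta$ that some stable procedure excludes with probability $\alpha+\beta$ from $N_0$ observations. Our set excludes it with probability $1-\beta$ from $CL_dHN_0$ observations.

\section{Conclusion}

Uniform validity, polynomial running time and near-optimal power at each system are compatible when the coefficients are estimated. The results have two limitations. First, they concern orders of magnitude. The test is conservative, its constants are not optimized, and in small regular problems the tests of GM and \citet{CSS} should be more powerful. Second, although validity holds for every covariance, instance optimality is proved only under Assumption \ref{assN}. Its extension to other covariance structures is open.

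\appendix
\section{Proofs of the main results}

Write $\hat M_0=M+E_0\Pi$ and $\hat M_{t,k}=M+E_{t,k}\Pi$. The child \eqref{child} is then $(E_{t,k}-E_0)^\top y_s(u)$. The lemmas used below are in Appendix \ref{appB}.

\begin{proof}[Proof of Theorem \ref{thmV}]
Fix $z\in X$ with $Mz\ge0$ and $\|\Pi z\|_\infty=1$, and fix $s$. We follow one path, starting from a root $u_0$ with $u_0^\top\Pi z=1$.

Suppose that $u_{t-1}$ has been chosen as a function of $\hat M_0$ and the batches at depths below $t$. If its program is infeasible, then $s$ does not succeed. Otherwise let $y=y_s(u_{t-1})$. The batches at depth $t$ are independent of $y$ and of each other. By Assumption \ref{assS}, with conditional probability at least $1-(2/3)^B$, some $k$ satisfies
\[
y^\top\hat M_{t,k}z\ge y^\top Mz\ge0 .
\]
Let $u_t$ be the child given by the first such $k$. By \eqref{feas},
\[
u_t^\top\Pi z=y^\top\hat M_{t,k}z-y^\top\hat M_0z\ge u_{t-1}^\top\Pi z .
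\]
If the path reaches depth $T$, then $\|u_T\|_1\ge u_T^\top\Pi z\ge1$, and $s$ does not succeed. Thus $s$ succeeds with probability at most $T(2/3)^B$. Since $T\le J$, the test rejects with probability at most $J^2e^{-B/3}\le\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmP}]
\underline{Step 1: a good event.} By Lemma \ref{lemK}(iii), some $s$ on the grid has $\nu_s\le2\nu(M)$. Apply Lemma \ref{lemC} to each batch, with $t^2=\log(3(BT+1)/\beta)$. If $n\ge CB^2t^2\nu(M)^2$, then with probability at least $1-\beta$ every batch error $E$ satisfies
\begin{equation}\label{good}
[E]_s\le\frac1{6B},\qquad r_s\|E\|_\infty\le\frac d{6B},
\end{equation}
where $[E]_s$ is defined in \eqref{defh}. Both $B$ and $t^2$ are at most $C\log\log(8d)$, and $T\le C\log(8d)$. The bound on $n$ therefore follows from the assumed bound on $N$. We show that $s$ succeeds on the event \eqref{good}.

\underline{Step 2: the programs have small solutions.} Fix any $u\in\R^d$, and write $h=h_s(u)$. Lemma \ref{lemK}(ii) gives $u^\top\Pi z\le2h\,\psi_s(\hat M_0z)$ for all $z\in X$. Equivalently,
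\[
\max_{z\in X,\ \|z\|\le1}\ \min_{y\in2hY_s}\ \{u^\top\Pi z+y^\top\hat M_0z\}\le0 .
\]
By the minimax theorem, some $y\in2hY_s$ satisfies \eqref{feas}. Its objective value in \eqref{QP} is at most $8h^2$. Hence the program is feasible and $y_s(u)\in3h_s(u)Y_s$.

\underline{Step 3: contraction.} If $u'$ is a child of $u$, then Step 2 and \eqref{good} give
\[
h_s(u')\le3h_s(u)\bigl([E_{t,k}]_s+[E_0]_s\bigr)\le h_s(u)/B .
\]
Each root has $h_s\le r_s$. A node $u$ at depth $T-1$ therefore has $\|y_s(u)\|_1\le3r_sB^{1-T}$. Each of its children has $\ell_1$ norm at most
\[
3r_sB^{1-T}\bigl(\|E_{T,k}\|_\infty+\|E_0\|_\infty\bigr)\le dB^{-T}\le1/2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmO}]
\underline{Part (i).} Set
\[
R=8/\beta,\qquad \delta=\min\bigl\{\eps/(5Rm),\ \sqrt{\eps/\kappa}\bigr\},\qquad \tau=\delta/\sqrt{N_0}.
\]
The matrix $\Sigma'=\Sigma-\delta^2\Sigma_0$ satisfies $(1-\eps)\Sigma\preceq\Sigma'\preceq\Sigma$. Let $G\sim\mathcal N(0,\Sigma_0)$ and $E'\sim\mathcal N(0,\Sigma'/N_0)$ be independent. Then $\bar M$ has the same law as $M'+E'\Pi$, where $M'=M+\tau G\Pi$.

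Suppose that $\tau\nu(M)\ge2R$. Since $\nu(M/\tau)=\tau\nu(M)$, Lemma \ref{lemMain} applies to $M/\tau$. With probability at least $1-7\beta/8$, it gives $z\in X$ with $\Pi z\ne0$ and
\[
\psi_1(M'z)\le5Rm\tau\|\Pi z\|\le\eps N_0^{-1/2}\|\Pi z\| .
\]
On this event $M'$ is nearly solvable. Conditionally on $G$, an $\eps$-stable test then rejects with probability at most $\alpha$. Its power at $M$ is thus at most $\alpha+7\beta/8$, a contradiction. Hence $\nu(M)^2<4R^2N_0/\delta^2\le CHN_0$.

\underline{Part (ii).} Assumption \ref{assN} implies Assumption \ref{assG}, and $HN_0\ge1$. The claim follows from part (i) and Theorem \ref{thmP}.

\underline{Part (iii).} Take $s$ with $\nu_s\le2\nu(M)$, and write $\bar M=M+\bar E\Pi$. By Lemma \ref{lemC}, $[\bar E]_s\le1/2$ with probability at least $1-\beta$. On this event, Lemma \ref{lemK}(ii) gives, for all $z\in X$,
\[
\psi_1(\bar Mz)\ge\psi_s(\bar Mz)\ge\tfrac12\psi_s(Mz)\ge\frac{\|\Pi z\|}{2r_s}\ge\frac{m\|\Pi z\|}{4\nu(M)} .
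\]
The threshold in \eqref{grid} is at most $Cm\|\Pi z\|$, so the test rejects if $N\ge C\nu(M)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propL}]
We use the standard second moment method \citep{IS}. Shift the mean of $N$ observations by a common random matrix $\Delta$, and let $\Delta'$ be an independent copy. The resulting mixture has divergence
\[
\chi^2=\E\exp\{N\operatorname{tr}(\Delta^\top\Delta')\}-1
\]
from the unshifted law. Rejection probabilities under the two laws differ by at most $\sqrt{\chi^2}/2$.

For (i) and (ii), start from $0\in\mathcal M_0$. Split the rows into $k$ equal blocks, and let $S$ contain one uniformly chosen row from each block. Take $\Delta=-a\one_S$. The overlap of two copies of $S$ is Binomial$(k,k/p)$, so
\[
\chi^2\le\exp\{(k^2/p)(e^{Na^2}-1)\}-1 .
\]
This is below $\beta^2$ in case (i) with $k=1$, and in case (ii) with $k=\sqrt p$. The test therefore has power below $\alpha+\beta$ at some $M=-a\one_S$. In case (i), the competitor is the one-sided $z$-test on the row in $S$, with its threshold raised by $\eps$. In case (ii), it is the one-sided $z$-test on the sum of the rows in $S$.

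For (iii), let $x$ be uniform on $\{\pm d^{-1/2}\}^d$, and take $\Delta=-Mxx^\top$. Then $(M+\Delta)x=0$, and one of $\pm x$ is in $X$. Hence $M+\Delta\in\mathcal M_0$. Since $x^\top x'$ is sub-Gaussian with variance proxy $1/d$,
\[
\chi^2+1=\E\exp\{2N\rho^2(x^\top x')^2\}\le(1-4N\rho^2/d)^{-1/2}.
\]
Thus $\chi^2<\beta^2$ when $c$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmH}]
\underline{Step 1: the reduction.} Choose $\gamma\in(2a,1/2)$. Set $\ell=\lfloor d^\gamma\rfloor$ and $\omega=2\sqrt{(\log d)/\ell}$. Given a graph on $[d]$, let $W$ have entries $+1$ on the edges and the diagonal, and $-1$ elsewhere. Let $M^*$ consist of $d$ copies of each row of
\[
\begin{bmatrix}-\one^\top\\ \omega^{-1}(W-\ell I_d)\end{bmatrix},
\qquad\text{and set}\qquad M=\frac{\eps}{\sqrt{N\ell}}\,M^* .
\]
Add independent $\mathcal N(0,1/N)$ noise to the entries of $M$, and run the supposed test. The test reads polynomially many bits, and these can be sampled in polynomial time with total variation error $o(1)$.

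\underline{Step 2: a planted clique.} Let $S$ be the clique and $z=\one_S/\ell$. For $i\in S$, we have $((W-\ell I_d)z)_i=0$. For $i\notin S$, Hoeffding's inequality gives $(Wz)_i\ge-\omega$ with probability at least $1-d^{-2}$. Hence $M^*z\ge-\one$ with probability at least $1-1/d$. Since $\|z\|=\ell^{-1/2}$, the matrix $M$ is then nearly solvable. The test rejects with probability at most $\alpha+o(1)$.

\underline{Step 3: no planted clique.} Let $k=\lceil\ell^{3/2}\rceil$, and let $\mu$ be the largest spectral norm of a $k\times k$ submatrix of $W$. For unit vectors $x$ and $x'$, Hoeffding's inequality gives
\[
P\{x^\top(W-I_d)x'>t\}\le e^{-t^2/4}.
\]
Take a $1/4$-net of at most $9^k$ unit vectors on each support of size $k$. A union bound over at most $(9d)^{2k}$ pairs shows that $\mu\le C\sqrt{k\log d}$ with probability $1-o(1)$. We work on this event.

Let $x$ belong to the set $K_1$ of the matrix $M^*$. Then $x\ge0$, $\|x\|_1\le1$ and $(W-\ell I_d)x\ge-\omega\one$. Sort the coordinates of $x$ in decreasing order and group them into blocks of size $k$. The Euclidean norm of each block after the first is at most $k^{-1/2}$ times the $\ell_1$ norm of its predecessor. The norms of the blocks therefore sum to at most $\|x\|+k^{-1/2}$, and
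\[
\ell\|x\|^2\le x^\top Wx+\omega\le2\mu\|x\|^2+2\mu/k+\omega .
\]
Since $\mu=o(\ell)$ and $\mu/k=o(\omega)$, we obtain $r_1^2\le2\omega/\ell$ for large $d$.

For $s=d^{-1/2}$, the uniform weights on the $d$ copies of any row lie in $Y_s$. Hence $K_s=K_1$ and $\nu(M^*)\le(1+m)r_1$. It follows that
\[
\nu(M)^2=N\ell\eps^{-2}\nu(M^*)^2\le2N\eps^{-2}(1+m)^2\omega=o(Nd^{-a}).
\]
The test therefore rejects with probability at least $\alpha+\beta-o(1)$. Together with Step 2, this contradicts the conjecture.
\end{proof}

\section{Supporting Lemmas}\label{appB}

For $u\in\R^d$ and $E\in\R^{p\times d}$, define
\begin{equation}\label{defh}
h_s(u)=\sup_{x\in K_s}u^\top x,\qquad [E]_s=\sup_{y\in Y_s,\ x\in K_s}|y^\top Ex| .
\end{equation}
We use the following elementary facts. The function $\psi_s$ is nonnegative and sublinear. We have $m\ge1$, $r_s>0$ and $w_s\le\sqrt d\,r_s$. If $\zeta\sim\mathcal N(0,\Omega)$, then $\E\psi_s(\zeta)\le\E\psi_1(\zeta)\le m$.

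\begin{lemma}\label{lemK}
\begin{enumerate}[i)]
\item If $M\in\mathcal M_0$, then $r_s=\infty$ for all $s$. Otherwise $r_s$ and $w_s$ are finite, continuous and nonincreasing in $s$.
\item Let $M\notin\mathcal M_0$ and $z\in X$. Then $\Pi z\in\psi_s(Mz)K_s$. If $[E]_s\le1/2$, then $\psi_s((M+E\Pi)z)\ge\psi_s(Mz)/2$.
\item Some $s\in\{1,1/2,\dots,2^{1-J}\}$ has $\nu_s\le2\nu(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $s\le s'$, we have $(s/s')Y_{s'}\subseteq Y_s\subseteq Y_{s'}$. Hence $K_{s'}\subseteq K_s\subseteq(s'/s)K_{s'}$. The polyhedron $Z_1$ is the sum of a polytope and the cone $\{z\in X:Mz\ge0\}$. So $K_1$ is unbounded exactly when $M\in\mathcal M_0$. The claims follow.

(ii) If $\psi_s(Mz)>0$, the first claim follows by rescaling $z$. If $\psi_s(Mz)=0$, all positive multiples of $\Pi z$ lie in the bounded set $K_s$, so $\Pi z=0$. Consequently,
\[
\psi_s(Mz)\le\psi_s((M+E\Pi)z)+\psi_s(-E\Pi z)\le\psi_s((M+E\Pi)z)+[E]_s\psi_s(Mz).
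\]

(iii) Let $s_0=2^{1-J}\le1/d$. If $s\ge s_0$, some grid point $s'\in[s,2s]$ has $\nu_{s'}\le2\nu_s$ by monotonicity. If $s<s_0$, then $\nu_{s_0}\le(1+m)r_{s_0}\le2mr_s\le2\nu_s$.
\end{proof}

The next lemma is a sub-Gaussian form of Chevet's inequality.

\begin{lemma}\label{lemC}
Let Assumption \ref{assG} hold, let $M\notin\mathcal M_0$, and let $E$ be the error of an average of $n$ observations. For $t\ge0$, with probability at least $1-3e^{-t^2}$,
\[
\max\bigl\{[E]_s,\ r_s\|E\|_\infty/d\bigr\}\le C(1+t)\nu_s/\sqrt n .
\]
\end{lemma}

\begin{proof}
We use Talagrand's comparison inequality \citep[Sections 8.5--8.6]{Ver}. Let $\mathcal T$ be a bounded Euclidean set containing $0$. Let $(\xi_a)_{a\in\mathcal T}$ have $\xi_0=0$ and centered sub-Gaussian increments with variance proxy $2\|a-a'\|^2$. The inequality states that, with probability at least $1-2e^{-t^2}$,
\[
\sup_a|\xi_a|\le C\Bigl(\E\sup_ag^\top a+t\sup_a\|a\|\Bigr),
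\]
where $g$ is a standard normal vector.

Index $\sqrt n\,y^\top Ex$ by $a=(r_s\Omega^{1/2}y,\ sx)$, for $y\in Y_s$ and $x\in K_s$. This is well defined because the columns of $E$ lie in the range of $\Omega$ almost surely. The increment condition follows from Assumption \ref{assG} and
\[
\|\Omega^{1/2}(yx^\top-y'x'^\top)\|_F\le r_s\|y-y'\|_\Omega+s\|x-x'\| .
\]
We have $\E\sup_a g^\top a\le mr_s+sw_s=\nu_s$ and $\sup_a\|a\|\le\sqrt2\,sr_s\le\sqrt2\,\nu_s$. This gives the bound on $[E]_s$.

Next, $\|E\|_\infty$ is the maximum of $p2^d$ signed row sums, each sub-Gaussian with variance proxy $d/n$. With probability at least $1-e^{-t^2}$, it is at most
\[
\{2d(\log p+d\log2+t^2)/n\}^{1/2}\le Cdm(1+t)/\sqrt n .
\]
The second bound follows because $mr_s\le\nu_s$.
\end{proof}

We use the following form of Gordon's theorem.

\begin{lemma}\label{lemG}
Let $Y\subset\R^p$ and $Z\subset\R^q$ be compact, and let $f$ be continuous on $Y\times Z$. Let $G\sim\mathcal N(0,\Sigma_0)$, and let $g\sim\mathcal N(0,I_d)$ and $\zeta\sim\mathcal N(0,\Omega)$ be independent. Define
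\begin{align*}
V&=\min_{y\in Y}\max_{x\in Z}\ \{y^\top G\Pi x+f(y,x)\},\\
V'&=\min_{y\in Y}\max_{x\in Z}\ \{\|y\|_\Omega\,g^\top\Pi x+\|\Pi x\|\,y^\top\zeta+f(y,x)\}.
\end{align*}
Then $P(V<v)\le2P(V'\le v)$ for all $v\in\R$.
\end{lemma}

\begin{proof}
When $\Omega$ and $\Pi$ are identity matrices, this is Theorem II.1(i) of \citet{TOH}. In general, $G\Pi$ has the law of $\Omega^{1/2}G_0\Pi^\top\Pi$, where $G_0$ is a $p\times q$ standard normal matrix. Replace $\Omega^{1/2}$ and $\Pi^\top\Pi$ by the invertible matrices $\Omega^{1/2}+\delta I$ and $\Pi^\top\Pi+\delta I$. The cited result then applies after a linear change of variables. As $\delta\downarrow0$, both values converge almost surely, by compactness. The inequality passes to the limit by Fatou's lemma.
\end{proof}

The last lemma is the core of the lower bound. It shows that noise makes any system with a large condition number nearly solvable.

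\begin{lemma}\label{lemMain}
Let $R\ge8$, $\nu(M)\ge2R$ and $G\sim\mathcal N(0,\Sigma_0)$. With probability at least $1-7/R$, there exists $z\in X$ with $\Pi z\ne0$ and
\[
\psi_1((M+G\Pi)z)\le5Rm\|\Pi z\| .
\]
\end{lemma}

\begin{proof}
For any fixed $z_0$, Markov's inequality gives
\begin{equation}\label{markov}
P\{\psi_1(G\Pi z_0)>Rm\|\Pi z_0\|\}\le1/R .
\end{equation}
If $mr_1>1$, choose $z_0\in Z_1$ with $m\|\Pi z_0\|\ge1$. Outside the event in \eqref{markov}, we have $\psi_1((M+G\Pi)z_0)\le(1+R)m\|\Pi z_0\|$, which proves the claim. Assume from now on that $mr_1\le1$. In particular, $M\notin\mathcal M_0$.

\underline{Step 1: balancing width and radius.} At $s=1$, we have $w_1\ge2R-1>Rmr_1$. For small $s$, we have $sw_s\le s\sqrt d\,r_s<Rmr_s$. By continuity, some $s\in(0,1)$ satisfies $sw_s=Rmr_s$. Fix this $s$, and write $r=r_s$ and $w=w_s$. Since $(1+R)mr=\nu_s\ge2R$,
\begin{equation}\label{bal}
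mr\ge1,\qquad w\ge R/s,\qquad w\ge Rr .
\end{equation}

\underline{Step 2: a family of long approximate solutions.} Choose $z_0\in Z_s$ with $\|\Pi z_0\|\ge2r/3$. Let $Z$ be the intersection of $Z_s$ with a closed ball centered at the origin. By monotone convergence, we can take the ball so large that $\E\max_{x\in Z}g^\top\Pi x\ge3w/4$. For each $x\in Z$, the point $z_x=3z_0+x$ lies in $X$ and satisfies
\[
\|\Pi z_x\|\ge r,\qquad \psi_s(Mz_x)\le4 .
\]
Every $y\in Y_1$ belongs to $\max\{1,\|y\|_\Omega/s\}Y_s$. Therefore
\begin{equation}\label{drift}
y^\top Mz_x\ge-4-4\|y\|_\Omega/s\qquad\text{for all }y\in Y_1,\ x\in Z .
\end{equation}

\underline{Step 3: fitting $x$ to the noise.} Apply Lemma \ref{lemG} with $Y=Y_1$ and $f(y,x)=y^\top Mz_x$. The function $g\mapsto\max_{x\in Z}g^\top\Pi x$ is $r$-Lipschitz. Its variance is therefore at most $r^2$, by the Gaussian Poincar\'e inequality. By Chebyshev's inequality and \eqref{bal}, with probability at least $1-16/R^2$ some $x^*\in Z$ has
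\[
g^\top\Pi x^*\ge w/2\ge4/s .
\]
With probability at least $1-1/R$, we also have $\psi_1(\zeta)\le Rm$.

On these two events, take $x=x^*$ in $V'$ for every $y$. The term $\|y\|_\Omega\,g^\top\Pi x^*$ offsets the last term in \eqref{drift}. This gives $V'\ge-4-Rmr>-2Rmr$. Hence
\[
P(V<-2Rmr)\le2(16/R^2+1/R)\le6/R .
\]

\underline{Step 4: conclusion.} The objective in $V$ is affine in each argument, and $Y_1$ and $Z$ are compact and convex. By the minimax theorem,
\[
-V=\min_{x\in Z}\psi_1(Mz_x+G\Pi x).
\]
Let $x$ attain this minimum. By Step 3 and \eqref{markov}, with probability at least $1-7/R$,
\[
\psi_1((M+G\Pi)z_x)\le-V+3\psi_1(G\Pi z_0)\le5Rmr\le5Rm\|\Pi z_x\| .\qedhere
\]
\end{proof}

\end{document}
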